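\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{{\bf 1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Symmetry breaking in the Villain and XY models\\ on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Mermin--Wagner theorem forbids spontaneous magnetization of continuous spins on a recurrent graph. We prove a converse for the Villain and XY models: they order at low temperature on every bounded degree graph of isoperimetric dimension larger than two. In particular, on a transitive graph, they order and their random clusters percolate at low temperature if and only if the graph is transient. The proof uses neither reflection positivity nor a low temperature expansion. It shows that an external field can be traded for a small decrease of the temperature, which also gives a finite-size criterion for the ordered phase. We end with some open problems.
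\end{abstract}

\section{Introduction}

In the XY model each vertex of a graph carries a unit vector of the plane, and neighboring vectors tend to align. The Villain model is the variant whose edge weight is the heat kernel of the circle. On $\Z^d$, neither model has a spontaneous magnetization when $d\le 2$ \cite{MW,McS}, and both have one at low temperature when $d\ge3$ \cite{FSS,FS82}. The usual explanation is the spin-wave approximation, which treats the angles as a Gaussian free field. With pinned boundary spins it predicts
$$
\langle\cos\theta_x\rangle\approx \exp\big(-R(x\leftrightarrow\partial)/2\beta\big),
$$
where $R$ is the effective resistance. The property of the graph that matters should therefore be transience.

\medskip

One half of this prediction is a theorem: there is no order on a recurrent graph \cite{Cassi,MeW}. The other half is harder, because the approximation ignores vortices, and the known proofs need some additional structure. Reflection positivity \cite{FSS} needs symmetries. The duality arguments of \cite{FS82,KK} use the cell structure of $\Z^d$. Trees can be treated by recursion \cite{PS}. The most flexible method so far is that of Garban and Spencer \cite{GS}, which builds on \cite{Abbe} and was carried over to random environments in \cite{DG}. It requires a random infinite path whose number of intersections with an independent copy has exponential tails \cite{BPP}. To our knowledge, none of these methods applies to general Cayley graphs of intermediate growth, or to graphs about which one only knows an isoperimetric inequality.

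\medskip

The question also has a geometric form. Extending work of Chayes \cite{Chayes}, Dub\'edat and Falconet \cite{DF} constructed random clusters for both models such that
$$
\langle\cos\theta_x\rangle\asymp\P(x\leftrightarrow\partial),
$$
and the existence of infinite clusters is among the problems they raise. For Bernoulli percolation, the corresponding problem on general graphs was solved by Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY}. They proved $p_c<1$ in isoperimetric dimension larger than four, and deduced it for all transitive graphs of superlinear growth. Easo, Severo and Tassion \cite{EST} then reached all uniformly transient graphs. Order for continuous spins is a stronger property, as the example of $\Z^2$ shows.

\medskip

We prove the missing half of the prediction for a large class of graphs. Theorem \ref{thm:main} below states that both models order at low temperature on every bounded degree graph satisfying, for some $\kappa>0$,
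\begin{equation}\label{eq:iso}
|\partial S|\ \ge\ \kappa\,|S|^{1/2}\log^4(1+|S|)\qquad\text{for all finite sets of vertices } S.
\end{equation}
The square lattice satisfies this inequality without the logarithm, so the exponent $1/2$ cannot be lowered. For transitive graphs we obtain the exact answer in Theorem \ref{thm:transitive}:
$$
\beta_c<\infty\quad\Longleftrightarrow\quad\text{the graph is transient.}
$$
Both theorems come from Proposition \ref{prop:criterion}, which holds at all temperatures. It says that if the magnetization in a small field $h$ is not too small, then it survives at $h=0$ after a slight increase of $\beta$. As a by-product, the critical point $\beta_c$ of the XY model is upper semicontinuous under local convergence of transient Cayley graphs.

\medskip

Here is the mechanism, informally and on $\Z^d$. In a field $h$, the truncated two-point function has total mass $O(1/h)$. The two-point function, averaged over a ball with many more than $1/h$ sites, is therefore close to the square of the magnetization. Now divide the field by two. This changes the pressure by at most $h$, so for typical $\beta$ it changes the energy of an edge by $O(h)$. A Cauchy--Schwarz form of Ginibre's inequality then bounds the change of the two-point function at distance $r$ by $O(r\sqrt h)$. When $d>2$ we can choose $r$ with $r^2\ll 1/h\ll r^d$. So each halving of the field costs a positive power of $h$, and these costs are summable. On a general graph, we run this argument in a metric defined by the model itself.

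\medskip

The ingredients are classical. Lemma \ref{lem:cs} comes from Ginibre's duplication of variables \cite{Ginibre}. With an arithmetic mean in place of a geometric mean, it is the kind of inequality by which Messager, Miracle-Sol\'e and Pfister \cite{MMP}, following Lebowitz \cite{Lebowitz}, showed that the energy determines the state. Lemma \ref{lem:gauss} is a form of the Gaussian inequality of \cite{BFS}, and Lemma \ref{lem:ly} is a Cauchy estimate based on the Lee--Yang theorem. Comparing two partial derivatives and moving along a curve is the method of Aizenman and Grimmett \cite{AG}. The removal of an auxiliary field, scale by scale and at a summable cost, appears in \cite{DGRSY}. The random partition in Lemma \ref{lem:partition} is that of Calinescu, Karloff and Rabani \cite{CKR}.

\medskip

Section 2 defines the models and the cable approximation that lets us treat them together. Section 3 contains three estimates on the response of the magnetization to a perturbation. In Section 4 we combine them into a differential inequality and prove the two theorems. Section 5.1 gives consequences for the critical point, and Section 5.2 describes what remains open.

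\section{The models and their cable approximation}

\paragraph{Graphs.} Throughout, $\G=(V,E)$ is an infinite connected graph with degrees at most $\Delta$. For a finite set $S\subset V$, let $\partial S$ be the set of edges with exactly one endpoint in $S$, and put
$$
\iota(n)=\min\big\{|\partial S|/|S|:\ 0<|S|\le n\big\}.
$$
We say that $\G$ has isoperimetric dimension at least $d$ if $|\partial S|\ge\kappa|S|^{1-1/d}$ for some $\kappa>0$ and all finite $S$. For $d>2$ this implies \eqref{eq:iso}, with another constant.

\paragraph{XY and Villain models.} Let $\Lambda\subset V$ be finite and let $E_\Lambda$ be the set of edges with at least one endpoint in $\Lambda$. We pin the boundary: $\theta_x=0$ for $x\notin\Lambda$. The angles $(\theta_x)_{x\in\Lambda}$ have density proportional to $\prod_{xy\in E_\Lambda}w(\theta_x-\theta_y)$, where
$$
w(\theta)=e^{\beta\cos\theta}\quad\text{(XY)},\qquad\qquad w(\theta)=\sum_{j\in\Z}e^{-\frac\beta2(\theta+2\pi j)^2}\quad\text{(Villain)}.
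$$
On a transitive graph, $\beta_c$ is the infimum of the values of $\beta$ for which $\inf_\Lambda\langle\cos\theta_x\rangle>0$.

Given the spins, the random clusters of \cite{DF} are formed by opening edges independently. In the XY model, $xy$ is open with probability $1-\exp(-2\beta(\cos\theta_x\cos\theta_y)_+)$. In the Villain model, it is open if a Brownian bridge on the circle, of duration $1/\beta$ and joining the two spins, avoids $\pm i$. By \cite[Propositions 3.2 and 4.2]{DF}, there is $\delta=\delta(\beta,\Delta)>0$ such that
\begin{equation}\label{eq:DF}
\delta\,\P(x\leftrightarrow V\setminus\Lambda)\le\langle\cos\theta_x\rangle\le\P(x\leftrightarrow V\setminus\Lambda).
\end{equation}

\paragraph{Cable systems.} Fix an integer $k\ge1$. Replace each edge of $E_\Lambda$ by a path of $k$ \emph{links}, which we call its \emph{cable}. Let $\Lambda_k$ consist of $\Lambda$ and of the interior points of the cables. Put $\nu_z=1$ for $z\in\Lambda$ and $\nu_z=1/k$ for the interior points. For $h\ge0$, consider the density on $(\theta_z)_{z\in\Lambda_k}$ proportional to
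\begin{equation}\label{eq:model}
\exp\Big(k\beta\sum_{\text{links }zz'}\cos(\theta_z-\theta_{z'})+h\sum_{z\in\Lambda_k}\nu_z\cos\theta_z\Big).
\end{equation}
For $k=1$ this is the XY model in a field. For $h=0$ and $k\to\infty$, the law of $(\theta_x)_{x\in\Lambda}$ converges to the Villain model \cite{NW}; see also \cite[Proposition 3.8]{DvEG}. We work with \eqref{eq:model}, and all constants are independent of $\Lambda$ and $k$. A reader interested only in the XY model can take $k=1$.

We write $m_z=m_z(\beta,h)=\langle\cos\theta_z\rangle$, and $f(a)=\langle\cos(a\cdot\theta)\rangle=\langle e^{ia\cdot\theta}\rangle$ for $a\in\Z^{\Lambda_k}$. The coordinate vectors are $\delta_z$. For a pinned vertex $z$ we set $\delta_z=0$ and $m_z=1$.

\paragraph{Two classical theorems.} The first is Ginibre's inequality \cite{Ginibre}. For a weight of the form $\exp(\sum_cJ_c\cos(c\cdot\theta))$, with finitely many integer vectors $c$ and $J_c\ge0$, each $f(a)$ is nonnegative and nondecreasing in every $J_c$. Equivalently, $\cos(a\cdot\theta)$ and $\cos(c\cdot\theta)$ are nonnegatively correlated. Pinning a spin amounts to giving it an infinite field. So $m_z$ is nondecreasing in $\beta$ and $h$, and nonincreasing in $\Lambda$. It is also at least as large as in any finite subsystem with free boundary conditions.

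The second is the Lee--Yang theorem for two-component spins \cite{Dunlop}, \cite[Section 4]{LS}. Consider a finite XY model with nonnegative couplings and complex fields $H^1_z\cos\theta_z+H^2_z\sin\theta_z$. Its partition function does not vanish if
\begin{equation}\label{eq:LYdomain}
\Re H^1_z>|\Im H^2_z|\qquad\text{for all }z.
\end{equation}

\section{Response of the magnetization}

Fix $\beta,h>0$ and a point $o\in\Lambda_k$. For $a\in\Z^{\Lambda_k}$ and any site $z$, let
$$
\Gamma(a)=\langle\cos\theta_o\cos(a\cdot\theta)\rangle-m_of(a),\qquad T_z=\langle\sin\theta_o\sin\theta_z\rangle .
$$
Thus $\Gamma(a)$ is the derivative of $m_o$ with respect to a coupling $\cos(a\cdot\theta)$. In particular,
\begin{equation}\label{eq:derivatives}
\partial_hm_o=\sum_{z\in\Lambda_k}\nu_z\Gamma(\delta_z),\qquad
\partial_\beta m_o=k\sum_{\text{links }zz'}\Gamma(\delta_z-\delta_{z'}).
\end{equation}
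The first lemma shows that $\Gamma/f$ varies slowly across a link that has little influence on $m_o$.

\begin{Lem}\label{lem:cs}
For all $a,b\in\Z^{\Lambda_k}$, we have $\Gamma(a)\ge0$ and
$$
\big|f(b)\Gamma(a)-f(a)\Gamma(b)\big|\le\sqrt{\Gamma(a+b)\,\Gamma(a-b)} .
$$
\end{Lem}

\begin{proof}
Write the weight \eqref{eq:model} as $\exp(\sum_cJ_c\cos(c\cdot\theta))$, and let $\theta,\theta'$ be two independent samples. The map $(\alpha,\alpha')\mapsto(\alpha-\alpha',\alpha+\alpha')$ is a surjective endomorphism of a torus, so it preserves Haar measure. We may therefore take $\theta=\alpha-\alpha'$ and $\theta'=\alpha+\alpha'$, where $(\alpha,\alpha')$ has density proportional to
$$
\exp\Big(2\sum_cJ_c\cos(c\cdot\alpha)\cos(c\cdot\alpha')\Big).
$$
Expanding the exponential writes this density as a sum of terms $F(\alpha)F(\alpha')$ with $F$ real. Hence
$$
[u,v]=\E\big[2\sin\alpha_o\sin\alpha'_o\;u(\alpha)v(\alpha')\big]
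$$
is a symmetric positive semidefinite form on real functions. Let $s_a(\alpha)=\sin(a\cdot\alpha)$. We have
\begin{align*}
2\sin\alpha_o\sin\alpha_o'&=\cos\theta_o-\cos\theta_o',\\
2s_{a+b}(\alpha)s_{a-b}(\alpha')&=\cos(a\cdot\theta+b\cdot\theta')-\cos(b\cdot\theta+a\cdot\theta').
\end{align*}
Multiply these identities and take expectations. The terms containing sines of $\theta$ vanish by the symmetry $\theta\mapsto-\theta$, and we are left with
$$
[s_{a+b},s_{a-b}]=f(b)\Gamma(a)-f(a)\Gamma(b).
$$
The case $b=0$ gives $[s_a,s_a]=\Gamma(a)$. The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

The second lemma bounds all these responses by a single function, whose total mass is at most $1/h$.

\begin{Lem}\label{lem:gauss}
For all $a\in\Z^{\Lambda_k}$ and all sites $x,w,z$, we have $T_z\ge0$, $f(\delta_x-\delta_w)\ge m_xm_w$, and
$$
\sum_{z\in\Lambda_k}\nu_zT_z\le\frac1h,\qquad\qquad\Gamma(a)\le\sum_{z\in\Lambda_k}|a_z|\,T_z .
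$$
\end{Lem}

\begin{proof}
We use the random walk expansion of \cite{BFS}. Let $H_z\ge h\nu_z$ be the total field at $z$, including the couplings to pinned spins. For $r\in[0,1]^{\Lambda_k}$, let $\langle\cdot\rangle_r$ be the model with spins $\sigma_z=r_ze^{i\theta_z}$ and weight
$$
\exp\Big(k\beta\sum_{zz'}\Re(\sigma_z\bar\sigma_{z'})+\sum_zH_z\Re\sigma_z\Big),
$$
where the first sum is over links between unpinned sites. Our model is the case $r\equiv1$. For an entire function $F(\sigma,\bar\sigma)$ of one spin, one checks on monomials that
$$
\int_{|\sigma|=\rho}\sigma F=\int_0^{\rho^2}ds\int_{|\sigma|^2=s}\frac{\partial F}{\partial\bar\sigma},
$$
where each circle carries its uniform probability measure.

Let $X$ be a monomial in the spins and their conjugates. Apply this identity at $o$, with $F$ equal to $X$ times the weight. The derivative falls on $X$, on the field term, or on a link $oz$. In the last case a factor $\frac12k\beta\sigma_z$ appears, and we repeat the operation at $z$. After $j$ repetitions some site has been used at least $j/|\Lambda_k|$ times, so the nested radial integrals have volume at most $1/\lceil j/|\Lambda_k|\rceil!$. The other factors grow at most exponentially in $j$, so the remainder tends to zero. We obtain positive measures $W_z$ on $[0,1]^{\Lambda_k}$, which do not depend on $X$, such that
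\begin{equation}\label{eq:bfs}
\langle\sigma_oX\rangle=\sum_{z\in\Lambda_k}\int W_z(dr)\,\Big\langle\tfrac12H_zX+\frac{\partial X}{\partial\bar\sigma_z}\Big\rangle_r .
\end{equation}

Subtract the case $X=\sigma_z$ from the case $X=\bar\sigma_z$. Since $\langle\sigma_z\rangle_r=\langle\bar\sigma_z\rangle_r$, the total mass of $W_z$ is $2T_z$. In particular $T_z\ge0$. The case $X=1$ gives $\sum_zH_zT_z=m_o\le1$, which proves the bound on $\sum\nu_zT_z$.

Now let $X=\prod_z\sigma_z^{(a_z)_+}\bar\sigma_z^{(a_z)_-}$. Ginibre's inequality gives $\langle X\rangle_r\le f(a)$, and $|\partial X/\partial\bar\sigma_z|\le(a_z)_-$. So \eqref{eq:bfs} yields
$$
f(\delta_o+a)\le m_of(a)+2\sum_z(a_z)_-T_z .
$$
Averaging this over $a$ and $-a$ gives the bound on $\Gamma(a)$.

Finally, $o$ was arbitrary, so $\langle\sin\theta_x\sin\theta_w\rangle\ge0$. Together with $\langle\cos\theta_x\cos\theta_w\rangle\ge m_xm_w$, this gives $f(\delta_x-\delta_w)\ge m_xm_w$.
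\end{proof}

If two sites $x,w$ were independent, a coupling between them would act as a field $m_w$ at $x$ and a field $m_x$ at $w$. The third lemma controls the error
$$
U(x,w)=\Gamma(\delta_x-\delta_w)-m_x\Gamma(\delta_w)-m_w\Gamma(\delta_x).
$$

\begin{Lem}\label{lem:ly}
For all $\xi,\zeta:\Lambda\to[-1,1]$,
$$
\Big|\sum_{x,w\in\Lambda}\xi_x\zeta_w\,U(x,w)\Big|\le\frac{16}{h^2}.
$$
\end{Lem}

\begin{proof}
View $m_o$ as a holomorphic function of the fields $(H^1,H^2)$ in the domain \eqref{eq:LYdomain}. Our model is the point $H^1=H$, $H^2=0$, and at that point
$$
U(x,w)=\frac{\partial^2m_o}{\partial H^1_x\,\partial H^1_w}+\frac{\partial^2m_o}{\partial H^2_x\,\partial H^2_w}.
$$

We first check that $\Re m_o\ge0$ throughout \eqref{eq:LYdomain}. Attach a new spin to $o$, with a small coupling $J>0$ and a complex field $(s,0)$. This multiplies the partition function by
$$
I_0(s)+J\,I_0'(s)\,m_o+O(J^2),
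$$
locally uniformly in $s$, where $I_0$ is the modified Bessel function. Let $s_0$ be a zero of $I_0$. It is simple and purely imaginary, and the expression above has a zero at $s_0-Jm_o+O(J^2)$. By the Lee--Yang theorem this zero has nonpositive real part. Letting $J\to0$ gives $\Re m_o\ge0$.

Now add $\frac h2(\lambda\xi+\lambda'\zeta)$ to $H^1$, or to $H^2$, with $|\lambda|,|\lambda'|<1$. Since $H_x\ge h$ on $\Lambda$, we remain in \eqref{eq:LYdomain}. So $m_o$ becomes a holomorphic function $F$ on the bidisc with $\Re F\ge0$ and $F(0)\le1$. Integrating $\Re F$ against $\bar\lambda\bar\lambda'$ on tori of radius close to $1$ shows that the coefficient of $\lambda\lambda'$ in $F$ has modulus at most $2F(0)\le2$. Each of the two terms of $U$ therefore contributes at most $8/h^2$.
\end{proof}

\section{Removing the external field}

\paragraph{A differential inequality.} The following proposition compares the two derivatives in \eqref{eq:derivatives}. The graph enters only through $\Delta$ and $\iota$.

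\begin{Prop}\label{prop:diff}
There is $C=C(\Delta)$ with the following property. Let $\beta,h>0$, and let $\mu>0$ be such that $m_z\ge\mu$ for all $z\in\Lambda_k$. Then for all $o\in\Lambda_k$, all $\eps\in(0,1]$ and all integers $n\ge2$,
$$
h\,\partial_hm_o\le C\mu^{-7}\bigg(\eps+\frac1{nh}+\frac{\log n}{\iota(n)}\sqrt{\frac{h\,\partial_\beta m_o}{\eps}}\ \bigg).
$$
\end{Prop}

The proof uses the influences of the edges to define a metric. Sites whose ball in this metric contains at least $n$ points have a small total influence, by Lemma \ref{lem:ly}. The other sites are few, by the next lemma. In its statement, each edge $e\in E_\Lambda$ has a length $\ell(e)\ge0$, distances are measured along paths in $E_\Lambda$, and $B(w,r)$ is the closed ball of center $w$ and radius $r>0$.

\begin{Lem}\label{lem:partition}
Let $W\subset L\subset\Lambda$. Suppose that for each $w\in W$, the ball $B(w,r)$ is contained in $L$ and has fewer than $n$ vertices. Then
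$$
|W|\le\frac{8(1+\log n)}{r\,\iota(n)}\sum_{e\,:\,e\cap L\neq\emptyset}\ell(e).
$$
\end{Lem}

The lemma is proved at the end of this section.

\begin{proof}[Proof of Proposition \ref{prop:diff}]
Constants $C$ depend only on $\Delta$. Put
$$
g(x,w)=\frac{\Gamma(\delta_x-\delta_w)}{f(\delta_x-\delta_w)},\qquad g(x)=\frac{\Gamma(\delta_x)}{m_x}.
$$
Note that $g(w,w)=0$, that $g(x,w)=g(x)$ when $w$ is pinned, and that $g(x)=0$ when $x$ is pinned. For $e\in E_\Lambda$, define the following sums over the links of its cable:
$$
Y_e=k\sum_{zz'\subset e}\Gamma(\delta_z-\delta_{z'}),\qquad\tau_e=\frac1k\sum_{zz'\subset e}(T_z+T_{z'}).
$$
By \eqref{eq:derivatives} and Lemma \ref{lem:gauss},
\begin{equation}\label{eq:totals}
\sum_eY_e=\partial_\beta m_o,\qquad\sum_e\tau_e\le\frac Ch,\qquad\sum_{x\in\Lambda}T_x\le\frac1h,\qquad g(x)\le\frac{T_x}\mu .
\end{equation}

\smallskip
\textit{A Lipschitz bound.} For a link $zz'$, apply Lemma \ref{lem:cs} with $a=\delta_z-\delta_w$ and $b=\delta_{z'}-\delta_w$. By Lemma \ref{lem:gauss} we have $f(a)f(b)\ge\mu^4$ and $\Gamma(a+b)\le T_z+T_{z'}+2T_w$. Hence
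$$
|g(z,w)-g(z',w)|\le\mu^{-4}\sqrt{\Gamma(\delta_z-\delta_{z'})\,(T_z+T_{z'}+2T_w)} .
$$
Sum this along a cable and use the Cauchy--Schwarz inequality. For any two points $z,z'$ of the cable of $e$, endpoints included, we get
\begin{equation}\label{eq:lip}
|g(z,w)-g(z',w)|\le\mu^{-4}\sqrt{Y_e\,(\tau_e+2T_w)} .
\end{equation}
When $w$ is pinned this reads $|g(z)-g(z')|\le\mu^{-4}\sqrt{Y_e\tau_e}$.

We have $\Gamma(\delta_z)\le g(z)$, and the interior points of a cable have total weight less than $1$. Comparing each of them with an endpoint in $\Lambda$, we obtain from \eqref{eq:derivatives} and \eqref{eq:totals}
\begin{equation}\label{eq:reduce}
\partial_hm_o\le(\Delta+1)\sum_{w\in\Lambda}g(w)+C\mu^{-4}\sqrt{\partial_\beta m_o/h}.
\end{equation}
Since $\iota(n)\le\Delta$, the last term is of the required form. It remains to bound $\sum_{w\in\Lambda}g(w)$.

\smallskip
\textit{Level sets.} For $t\in2^{\Z}$, let
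$$
S_t=\{w\in\Lambda:\ t<g(w)\le2t,\ T_w\le t/\eps\},\qquad L_t=\{x\in\Lambda:\ t/2<g(x)<4t\}.
$$
The sets $S_t$ are disjoint, and each vertex belongs to at most three of the sets $L_t$. A vertex $w$ that lies in no $S_t$ satisfies $g(w)\le2\eps T_w$. So
\begin{equation}\label{eq:first}
\sum_{w\notin\bigcup_tS_t}g(w)\le\frac{2\eps}h .
\end{equation}
For each $t$, give the edges of $E_\Lambda$ the lengths
$$
\ell_t(e)=\mu^{-4}\sqrt{Y_e\,(\tau_e+2t/\eps)} .
$$
Write $d_t$ and $B_t$ for the corresponding distance and balls. By \eqref{eq:lip}, for all $w\in S_t$ and $x\in V$,
\begin{equation}\label{eq:metric}
|g(x)-g(w)|\le d_t(x,w),\qquad g(x,w)\le d_t(x,w).
\end{equation}
Let $r_t=\mu^2t/6$. The first inequality shows that $B_t(w,r_t)\subset L_t$ for $w\in S_t$. We call $w\in S_t$ \emph{large} if this ball has at least $n$ vertices, and \emph{small} otherwise.

\smallskip
\textit{Large vertices.} For each $t$, choose a maximal family of pairwise disjoint balls $C_{t,i}$ of radius $r_t$, centered at large vertices of $S_t$. By maximality, the ball of every large vertex of $S_t$ meets one of them. We can therefore partition the large vertices of $S_t$ into classes $A_{t,i}$ such that $d_t(x,w)\le3r_t$ for all $w\in A_{t,i}$ and $x\in C_{t,i}$. For such a pair, \eqref{eq:metric} gives
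$$
\Gamma(\delta_x-\delta_w)\le g(x,w)\le3r_t=\mu^2t/2 .
$$
On the other hand, $m_x\Gamma(\delta_w)=m_xm_wg(w)\ge\mu^2t$ and $m_w\Gamma(\delta_x)\ge0$. Hence
$$
-U(x,w)\ge\mu^2t/2\ge\mu^2g(w)/4 .
$$
Let $\epsilon_{t,i}$ be independent uniform signs, and put
$$
\xi=\frac13\sum_{t,i}\epsilon_{t,i}\ind_{C_{t,i}},\qquad\zeta=\sum_{t,i}\epsilon_{t,i}\ind_{A_{t,i}}.
$$
Both functions take values in $[-1,1]$. Apply Lemma \ref{lem:ly} and average over the signs. Since $|C_{t,i}|\ge n$, this gives
\begin{equation}\label{eq:second}
\frac{n\mu^2}4\sum_{w\text{ large}}g(w)\le-\sum_{t,i}\ \sum_{x\in C_{t,i},\,w\in A_{t,i}}U(x,w)\le\frac{48}{h^2}.
\end{equation}

\smallskip
\textit{Small vertices.} Apply Lemma \ref{lem:partition} to the small vertices of $S_t$, with $L=L_t$ and $r=r_t$. Since $g\le2t$ on $S_t$, we get
$$
\sum_{w\text{ small}}g(w)\le\frac{C\log n}{\mu^2\,\iota(n)}\sum_t\ \sum_{e\,:\,e\cap L_t\ne\emptyset}\ell_t(e).
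$$
An edge $e=xy$ meets $L_t$ for at most six values of $t$. For these values, $t\le2(T_x+T_y)/\mu$ by \eqref{eq:totals}. The double sum is therefore at most
$$
6\mu^{-4}\Big(\sum_eY_e\Big)^{1/2}\Big(\sum_{e=xy}\Big(\tau_e+\frac{4(T_x+T_y)}{\mu\eps}\Big)\Big)^{1/2}\le C\mu^{-9/2}\sqrt{\frac{\partial_\beta m_o}{\eps h}} .
$$
Thus
\begin{equation}\label{eq:third}
\sum_{w\text{ small}}g(w)\le C\mu^{-7}\,\frac{\log n}{\iota(n)}\sqrt{\frac{\partial_\beta m_o}{\eps h}} .
\end{equation}
Inserting \eqref{eq:first}, \eqref{eq:second} and \eqref{eq:third} in \eqref{eq:reduce}, and multiplying by $h$, proves the proposition.
\end{proof}

\paragraph{A criterion for order.} We now integrate the inequality down to $h=0$.

\begin{Prop}\label{prop:criterion}
Suppose that $\G$ satisfies \eqref{eq:iso}, and let $\omega(h)=(\log(e/h))^{-1/2}$. There is $C=C(\Delta,\kappa)$ with the following property. Let $\beta,\mu>0$ and $h\in(0,1]$ satisfy
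$$
m_z(\beta,h)\ge2\mu\quad\text{for all }z\in\Lambda_k,\qquad\text{and}\qquad\eta:=C\mu^{-7}\omega(h)<\mu .
$$
Then $m_z(\beta+\eta,0)\ge m_z(\beta,h)-\eta$ for all $z\in\Lambda_k$.

If $\G$ has isoperimetric dimension at least $d>2$, the same holds with $\omega(h)=h^{(d-2)/6d}$ and $C=C(\Delta,\kappa,d)$.
\end{Prop}

\begin{proof}
We apply Proposition \ref{prop:diff} at a field $s\in(0,1]$, with $n=\lceil2/(s\eps)\rceil$, so that $1/(ns)\le\eps$.

Under \eqref{eq:iso} we have $\iota(n)\ge c\,n^{-1/2}\log^4n$. Take $\eps=(\log(e/s))^{-3/2}$. Then
$$
\frac{\log n}{\iota(n)}\sqrt{\frac s\eps}\le\frac{C}{\eps\log^3(e/s)}=C\eps .
$$
In the second case $\iota(n)\ge\kappa n^{-1/d}$. Take $\eps=s^a$ with $a=(d-2)/6d$, so that $\frac12-\frac1d=3a$. Then
$$
\frac{\log n}{\iota(n)}\sqrt{\frac s\eps}\le C\log(e/s)\,s^{3a}\eps^{-1}\le C\eps .
$$
In both cases $\eps$ is a constant multiple of $s\,\omega'(s)$. Use $\sqrt y\le1+y$, and put $A=C\mu^{-7}$ with $C$ large enough. At every point of parameter space with field $s\in(0,1]$ and $\min_zm_z\ge\mu$, we obtain
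\begin{equation}\label{eq:pde}
\partial_hm_o\le A\,\omega'(s)\,(1+\partial_\beta m_o)\qquad\text{for all }o\in\Lambda_k .
\end{equation}

Follow the curve $\beta(s)=\beta+A(\omega(h)-\omega(s))$ as $s$ decreases from $h$ to $0$. As long as $\min_zm_z\ge\mu$ along it, \eqref{eq:pde} gives
$$
\frac{d}{ds}\,m_o(\beta(s),s)=\partial_hm_o-A\,\omega'(s)\,\partial_\beta m_o\le A\,\omega'(s).
$$
Consequently $m_o(\beta(s),s)\ge m_o(\beta,h)-\eta>\mu$ for every $o$. The set $\Lambda_k$ is finite, so $\min_zm_z$ is continuous along the curve. It therefore never reaches $\mu$, and the bound holds down to $s=0$, where $\beta(0)=\beta+\eta$.
\end{proof}

\paragraph{Order at low temperature.} In a fixed field, the hypothesis of Proposition \ref{prop:criterion} is easy to check when $\beta$ is large. This gives our main result.

\begin{thm}\label{thm:main}
Let $\G$ be an infinite connected graph with degrees at most $\Delta$ that satisfies \eqref{eq:iso}. For every $\eps>0$ there is $\beta_0=\beta_0(\Delta,\kappa,\eps)$ such that, in the XY model and in the Villain model without external field,
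$$
\langle\cos\theta_x\rangle\ge1-\eps\qquad\text{for all }\beta\ge\beta_0,\text{ all finite }\Lambda\text{ and all }x\in\Lambda .
$$
In particular, this holds on every bounded degree graph of isoperimetric dimension larger than two.
\end{thm}

\begin{proof}
We may assume $\eps<1/4$. Take $\mu=1/4$, and fix $h$ so small that $\eta\le\eps/2$ in Proposition \ref{prop:criterion}. Then fix $N\ge2$ such that a single spin in the field $Nh$ has magnetization larger than $1-\eps/4$.

Let $z\in\Lambda_k$. Choose a subtree of $\G$ with $N$ vertices, containing the vertex $z$ or the edge whose cable contains $z$. Replace its edges by cables. By Ginibre's inequality, $m_z(\beta,h)$ is at least the magnetization of $z$ in the model on this tree, with free boundary conditions and with the field $h$ at its $N$ original vertices only.

Without the field, the spin of $z$ is uniform and the increments along the links are independent. The cosine of each increment has mean $I_1(k\beta)/I_0(k\beta)\ge1-1/(k\beta)$. Any two spins of the tree therefore satisfy $\E[1-\cos(\theta_y-\theta_z)]\le N/\beta$. The field contributes a bounded, uniformly continuous density that depends on $N$ spins. So, as $\beta\to\infty$, the magnetization of $z$ converges to that of a single spin in the field $Nh$, uniformly in $k$, in $z$ and in the tree.

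Hence there is $\beta_1=\beta_1(N,h,\eps)$ such that $m_z(\beta_1,h)\ge1-\eps/2$ for all $\Lambda$, $k$ and $z$. Proposition \ref{prop:criterion} gives $m_z(\beta_1+\eta,0)\ge1-\eps$, and the bound persists for larger $\beta$ by monotonicity. Taking $k=1$ gives the XY model, and letting $k\to\infty$ gives the Villain model.
\end{proof}

For transitive graphs, the isoperimetric assumption turns out to be equivalent to transience.

\begin{thm}\label{thm:transitive}
Let $\G$ be an infinite, connected, locally finite transitive graph. For the XY model, and for the Villain model, the following are equivalent:
\begin{enumerate}
\item $\G$ is transient;
\item $\beta_c<\infty$;
\item the random clusters percolate for some $\beta$, in the sense that $\inf_\Lambda\P(x\leftrightarrow V\setminus\Lambda)>0$.
\end{enumerate}
\end{thm}

\begin{proof}
The last two statements are equivalent by \eqref{eq:DF}.

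Suppose that $\G$ is transient. We use two known facts. First, by the theorems of Gromov and Trofimov, a transitive graph is either recurrent or has balls of volume at least $cr^3$ for all radii $r$; see \cite{Trofimov} and \cite[Section 5]{Woess}. Second, in a transitive graph every finite set satisfies $|\partial S|\ge|S|/(2\rho)$, where $\rho$ is the least radius of a ball with at least $2|S|$ vertices; see \cite{CSC} for Cayley graphs and \cite{LP} in general. Together they show that $\G$ has isoperimetric dimension at least $3$. Theorem \ref{thm:main} then gives $\beta_c<\infty$.

The converse is the known half, and we recall the argument of \cite{McS}. Let $u$ be the potential of a unit current from $x$ to $V\setminus\Lambda$, equal to zero outside $\Lambda$ and interpolated linearly along the cables. Then $|\nabla_eu|\le1$ on every edge, and $u(x)=\sum_e(\nabla_eu)^2$ is the effective resistance $R_\Lambda$. Let $\lambda=\min(1,1/2\beta)$. Shift $\theta$ to $\theta+i\lambda u$ in the integral for $\langle e^{i\theta_x}\rangle$ at $h=0$, and use $\cosh y-1\le y^2$ for $|y|\le1$. This gives
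$$
m_x\le\exp(-\lambda R_\Lambda+\beta\lambda^2R_\Lambda)\le e^{-\lambda R_\Lambda/2},
$$
uniformly in $k$. If $\G$ is recurrent, then $R_\Lambda\to\infty$ as $\Lambda\uparrow V$, so $\beta_c=\infty$.
\end{proof}

\paragraph{Remark.} The XY clusters are dominated by Bernoulli percolation with parameter $1-e^{-2\beta}$. Theorem \ref{thm:main} therefore contains the statement that $p_c<1$ on graphs satisfying \eqref{eq:iso}, which is known from \cite{DGRSY,EST}.

\medskip

It remains to prove the geometric lemma.

\begin{proof}[Proof of Lemma \ref{lem:partition}]
Choose $\rho$ uniformly in $[0,r/4]$ and, independently, a uniform ordering of $W$. Assign each vertex $x$ to the first $w\in W$ such that $x\in B(w,\rho)$, if there is one. The resulting cells are disjoint subsets of $L$, they cover $W$, and each has fewer than $n$ vertices. Call an edge \emph{cut} if it lies in the boundary of a cell. A cut edge meets $L$ and lies in the boundary of at most two cells, so
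$$
|W|\le\sum_{\text{cells }S}|S|\le\frac1{\iota(n)}\sum_{\text{cells }S}|\partial S|\le\frac2{\iota(n)}\,\#\{\text{cut edges}\}.
$$
It suffices to show that an edge $e=xy$ is cut with probability at most $4(1+\log n)\ell(e)/r$.

This is trivial if $\ell(e)\ge r/4$, so suppose $\ell(e)<r/4$. List the points $w_1,w_2,\dots$ of $W$ at distance at most $r/4$ from $\{x,y\}$, in order of increasing distance. They all lie in $B(w_1,r)$, so there are fewer than $n$ of them.

If $e$ is cut, then the first center in the random ordering whose ball of radius $\rho$ meets $\{x,y\}$ has a ball containing exactly one of the two points. For this center to be $w_i$, the radius $\rho$ must lie in an interval of length at most $\ell(e)$. For such $\rho$, the balls of $w_1,\dots,w_i$ all meet $\{x,y\}$, so $w_i$ must also come first among these $i$ points. The probability that $e$ is cut is therefore at most
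$$
\sum_{i<n}\frac{4\ell(e)}r\cdot\frac1i\le\frac{4(1+\log n)\,\ell(e)}r .\qedhere
$$
\end{proof}

\section{Extensions, questions and open problems}

\subsection{The critical point of a transitive graph}

Proposition \ref{prop:criterion} is not restricted to low temperatures. We give two of its consequences for the XY model. On a transitive graph, let $M(\beta,h)$ be the decreasing limit of $m_x(\beta,h)$ as $\Lambda\uparrow V$.

\begin{Cor}\label{cor:critical}
\begin{enumerate}
\item If $\G$ is transitive and transient, there is $C=C(\G)$ such that for all $0<\beta<\beta_c$ and $h\in(0,1]$,
$$
M(\beta,h)\le C\,\frac{h^{1/144}}{\min(1,\beta_c-\beta)^{1/8}} .
$$
\item Let $\G_j$ be transitive graphs satisfying \eqref{eq:iso} with the same $\kappa$, and converging locally to a transitive graph $\G$. Then
$$
\limsup_{j\to\infty}\beta_c(\G_j)\le\beta_c(\G).
$$
\end{enumerate}
\end{Cor}

\begin{proof}
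For the first part, let $2\mu=M(\beta,h)$, so that $m_x\ge2\mu$ for all $\Lambda$ and $x$. We use Proposition \ref{prop:criterion} with $d=3$, that is, with $\eta=C\mu^{-7}h^{1/18}$. If $\eta<\min(\mu,\beta_c-\beta)$, then $M(\beta+\eta,0)>0$ although $\beta+\eta<\beta_c$, which is absurd. Hence $\eta\ge\mu\min(1,\beta_c-\beta)$, and the claim follows.

For the second part, we first note that for $h>0$ the magnetization with free boundary conditions also converges to $M(\beta,h)$. Indeed, by the proof of Lemma \ref{lem:ly}, the free and pinned magnetizations are holomorphic in $\{\Re h>0\}$ with nonnegative real part. By Vitali's theorem their monotone limits are analytic in $h>0$. These limits agree for large $h$. There, the conditional law of a spin depends on each neighbor in an $O(\beta/h)$-Lipschitz way for the Wasserstein distance, so the Gibbs measure is unique by Dobrushin's criterion \cite{Dobrushin}.

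Now let $\beta>\beta_c(\G)$ and $3\mu=M(\beta,0)>0$. Given $\eps>0$, fix $h>0$ so that $\eta<\min(\mu,\eps)$ in Proposition \ref{prop:criterion}. Since $M(\beta,h)\ge3\mu$, there is a ball of $\G$ whose center has magnetization at least $2\mu$ with free boundary conditions and field $h$. For large $j$, a copy of this ball surrounds every vertex of $\G_j$. By Ginibre's inequality, the hypothesis of Proposition \ref{prop:criterion} then holds in every finite subset of $\G_j$. So $\beta_c(\G_j)\le\beta+\eps$.
\end{proof}

The second proof shows that every $\beta>\beta_c$ can be certified to lie in the ordered phase by a computation in one finite ball, at a slightly smaller inverse temperature and in a small field.

By \cite{LMTT}, there is a universal $c>0$ such that every Cayley graph of at least cubic growth has balls of volume at least $cr^3$. So all transient Cayley graphs satisfy \eqref{eq:iso} with a universal $\kappa$, and the second part of Corollary \ref{cor:critical} applies to every locally convergent sequence of them. Theorem \ref{thm:main} also shows that $\beta_c$ is bounded, for both models, over all transient Cayley graphs of a given degree.

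\subsection{Questions and open problems}

\paragraph{The exact condition.} Transience alone is not sufficient on a general graph. A spherically symmetric tree with about $n^2$ vertices at depth $n$ is transient, but it has $p_c=1$ and so cannot order. Some uniformity is needed. Our condition \eqref{eq:iso} is probably not optimal, since any power of the logarithm larger than $1/2$ already implies transience \cite{Thomassen}.

\smallskip

\textbf{Question:} Do the Villain and XY models order at low temperature on every bounded degree graph whose effective resistance from a vertex to infinity is uniformly bounded?

\smallskip

For Bernoulli percolation, this condition is sufficient by \cite{EST}.

\paragraph{Sharpness and locality.} Corollary \ref{cor:critical} gives only one inequality in the analogue of Schramm's locality conjecture, which was proved for percolation in \cite{EH}. Its first part excludes, below $\beta_c$, a phase in which the magnetization vanishes like a very small power of $h$. It does not give exponential decay of correlations. See \cite{DL} for a discussion of sharpness on $\Z^d$.

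\smallskip

\textbf{Question:} Is the transition sharp on every transient transitive graph? Is $\beta_c$ continuous under local convergence of such graphs?

\paragraph{Spins with three or more components.} The spin-wave prediction is the same for the $O(N)$ models, and \cite{DF} defines clusters for them too. Our proof does not apply to them. Lemma \ref{lem:cs} and the monotonicity used in Lemma \ref{lem:gauss} rest on Ginibre's duplication, which uses the group structure of the circle.

\smallskip

\textbf{Question:} Does Theorem \ref{thm:transitive} hold for the Heisenberg model?

\end{document}
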